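\documentclass[a4paper,12pt]{report}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{palatino}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sR}{{}^*\R}
\newcommand{\sC}{{}^*\C}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pe}{\preccurlyeq}
\newcommand{\se}{\succcurlyeq}
\DeclareMathOperator{\ind}{ind}
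\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Logarithmic separatrices of vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\chapter*{Abstract}
\addcontentsline{toc}{chapter}{Abstract}

By the Camacho--Sad theorem an invariant curve passes through every singular point of a holomorphic vector field in the plane. In higher dimensions this is false. We show that a formal version of the theorem holds in every dimension, once Puiseux series are allowed to involve iterated logarithms.

In the first Chapter we introduce the field $\LL$ of Puiseux series in $t$, $\log t$, $\log\log t,\dots$ and state the results. Theorem \ref{main} says that for a formal vector field $V$ on $(\C^n,0)$ with an isolated zero of multiplicity greater than one, the equation $\gamma'=V(\gamma)$ has a nonzero solution in $\LL^n$ tending to the origin. By Theorem \ref{sep} every formal vector field has a logarithmic separatrix at each of its zeros. Neither exponentials nor irrational exponents are needed.

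The second Chapter treats polynomial vector fields. We attach an index to each finite system of asymptotic conditions on a solution. In Proposition \ref{key} we show that the conditions which force an exponential or an irrational exponent contribute nothing to the index.

In the last Chapter we pass to formal vector fields. Proposition \ref{hensel} corrects an approximate solution to an exact one, with a loss of precision depending only on $n$.

\chapter{Logarithmic separatrices}

In this Chapter we describe the problem and state our results. Then we collect the facts about the field $\LL$ which are used later. The most important of them is the embedding criterion of Proposition \ref{embed}.

\section{Introduction}

Let $V=(V_1,\dots,V_n)$ be a vector field whose components $V_i\in\C[[x_1,\dots,x_n]]$ vanish at the origin. Its \textit{multiplicity} is
$$\mu=\dim_\C\C[[x_1,\dots,x_n]]/(V_1,\dots,V_n),$$
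and the zero is \textit{isolated} if $\mu$ is finite. A \textit{separatrix} is a germ of a curve through the origin to which $V$ is tangent.

Camacho and Sad \cite{cs} proved that for $n=2$ a holomorphic vector field always has a separatrix. G\'omez-Mont and Luengo \cite{gl} found counterexamples for $n=3$, and Luengo and Olivares \cite{lo} for all $n\geq4$. The obstruction lies in a finite jet, and it excludes formal curves as well. This leaves the problem of finding a class of curves, as close as possible to Puiseux series, for which the separatrix theorem holds in all dimensions. Our answer is the following class.

\begin{definition}
Put $\ell_0=t$ and $\ell_{j+1}=\log\ell_j$. The field of \textup{logarithmic Puiseux series} is the union $\LL$ of the fields of iterated Laurent series
$$\LL_{r,N}=\C((\ell_r^{-1/N}))\cdots((\ell_1^{-1/N}))((t^{-1/N})),\qquad r\geq0,\ N\geq1.$$
Series are differentiated termwise, with $t'=1$ and $\ell_{j+1}'=\ell_j'/\ell_j$. A series has \textup{positive order} if only negative powers of $t$ occur in it.
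\end{definition}

Series of positive order can be substituted into formal power series.

\begin{definition}
A \textup{logarithmic separatrix} of $V$ is a nonzero $\gamma\in\LL^n$ of positive order, such that $V(\gamma)=h\gamma'$ for some $h\in\LL$.
\end{definition}

For $r=0$ these are the usual formal separatrices. We prove:

\begin{theorem}\label{main}
Let $V$ be a formal vector field on $(\C^n,0)$ with an isolated zero of multiplicity $\mu$. The following conditions are equivalent:
\begin{enumerate}
\item $\mu>1$,
\item there exists a nonzero $\gamma\in\LL^n$ of positive order with $\gamma'=V(\gamma)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sep}
Every formal, in particular every holomorphic, vector field on $(\C^n,0)$ which vanishes at the origin has a logarithmic separatrix.
\end{theorem}

Let us compare this with earlier work. Valuations obeying l'H\^opital's rule were studied by Rosenlicht \cite{ro}. They were used as generalized separatrices in the plane by Fortuny Ayuso \cite{fo}, and for non-oscillating real trajectories by Cano, Moussu and Rolin \cite{cmr}. Expansions of characteristic orbits of real plane fields, in which iterated logarithms appear, are given in \cite{zh}. For a single equation in one unknown, van der Hoeven \cite{vdh} produces complex transseries solutions by means of the Newton degree.

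In higher dimensions the closest result we know is \cite[Theorem 8.1]{sp}. For certain real polynomial systems on even-dimensional spheres it gives a trajectory with coordinates in a Hardy field. Its proof passes from finitely many inequalities at one scale to a valued differential field, and so does ours. Solutions in Hardy fields or in transseries can, however, be far from Puiseux series.

\begin{example}\label{bad}
For any real $\alpha$ the system $x'=-\alpha x^2y$, $y'=(\alpha-1)xy^2$ has the solution $(t^{-\alpha},t^{\alpha-1})$. The system $x'=-x^2$, $y'=-\frac12xy^3$, $z'=-\frac12xyz$ has the solution $(t^{-1},(\log t)^{-1/2},e^{-\sqrt{\log t}})$.
\end{example}

The main point of our proof is that at an isolated zero such solutions can always be avoided. We use resolution of singularities for varieties, but not for vector fields.

\section{Valued differential fields}

Let $K$ be a differential field of characteristic zero with a valuation $v$ and value group $\Gamma_K$. We write $a\pe b$ for $v(a)\geq v(b)$, and similarly $a\prec b$ and $a\asymp b$. We write $a\sim b$ for $a-b\prec b$, and $a^\dagger=a'/a$. Vectors and matrices are compared by their largest entries.

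\begin{definition}\label{hop}
We call $K$ a \textup{l'H\^opital field} if for all $a\in K$ and $g,h\in K^\times$:
\begin{enumerate}
\item[\textup{(H1)}] if $a\pe1$ and $g\not\asymp1$, then $a'\prec g^\dagger$,
\item[\textup{(H2)}] if $1\prec g\pe h$, then $g^\dagger\pe h^\dagger$.
\end{enumerate}
Such a field is \textup{d-valued} if its constants map onto its residue field. It is \textup{grounded} if among the elements $g^\dagger$ with $g\not\asymp1$ there is a $\pe$-smallest one.
\end{definition}

In \cite{adh} l'H\^opital fields are called pre-d-valued fields of H-type. We note one consequence of (H1). If $g,h\not\asymp1$ and $h^\dagger\pe g^\dagger$, then $(h^\dagger/g^\dagger)'\prec h^\dagger$, that is
\begin{equation}\label{dagger}
(h^\dagger/g^\dagger)^\dagger\prec g^\dagger .
\end{equation}

We need the following results of Aschenbrenner, van den Dries and van der Hoeven. The notions \textit{$\omega$-free} and \textit{newtonian} are defined in \cite{adh}, and we use them only through this theorem. An extension is \textit{immediate} if it has the same value group and residue field.

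\begin{theorem}[\cite{adh}]\label{adh}
All fields and extensions below are l'H\^opital fields.
\begin{enumerate}
\item A grounded field has a d-valued extension with the same value group and residue field. The algebraic closure of a d-valued field is d-valued \textup{(Sections 10.1 and 10.3)}.
\item Let $K$ be d-valued and grounded, and let $h\succ1$ have the smallest $h^\dagger$. Then there is a grounded d-valued extension $K(y)$ with the same residue field, such that $y'=h^\dagger$, $y\succ1$, $\Gamma_{K(y)}=\Gamma_K\oplus\Z v(y)$, and $y^\dagger$ is the smallest in $K(y)$ \textup{(Section 10.2)}.
\item An ungrounded directed union of grounded fields is $\omega$-free \textup{(Section 11.7)}.
\item Let $K$ be d-valued and $\omega$-free, with $\Gamma_K$ divisible. Then $K$ has an immediate newtonian extension. It is henselian and its derivation is surjective. Every immediate differentially algebraic extension of $K$ embeds over $K$ into every $\omega$-free newtonian extension of $K$ \textup{(Theorem 13.6.1 and Sections 14.2, 14.3, 14.5)}.
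\item A directed union of spherically complete grounded d-valued fields is newtonian if its derivation is surjective \textup{(Theorem 15.0.1)}.
\item Over an algebraically closed, d-valued, $\omega$-free and newtonian field every monic linear differential operator is a product of operators of order one \textup{(Sections 5.8 and 14.5)}.
\end{enumerate}
\end{theorem}

\section{Linear equations}

We value $\LL$ by leading monomials, so that $1\prec\ell_{j+1}^m\prec\ell_j$ for all $j$ and all $m\geq1$. The field $\LL$ is algebraically closed. Each $\LL_{r,N}$ is a spherically complete grounded d-valued field, and $a'\pe a/t$ for all $a\in\LL$.

\begin{lemma}\label{first}
Let $E=\LL_{r,N}$, $\lambda=\ell_{r+1}$ and $a\in E$. For every $b\in E[\lambda]$ with $b\pe t^{-m}$ there exists $y\in E[\lambda]$, such that $y'-ay=b$ and $y\pe t^{2-m}$.
\end{lemma}

\begin{proof}
Put $\theta=\lambda'=1/(\ell_0\cdots\ell_r)$. In $E$ we have $\fm^\dagger\se\theta$ for monomials $\fm\neq1$, and $e'\prec\theta$ for $e\pe1$. Call a monomial $\fm$ \textit{resonant} if $\fm^\dagger-a\prec\theta$. If the leading monomial $\fn$ of $y\in E$ is not resonant, then
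$$y'-ay\sim y(\fn^\dagger-a)\se\theta y.$$
In particular the map $\fn\mapsto\fn'-a\fn$ preserves $\prec$ on non-resonant monomials.

Let $\fp$ be a monomial such that $\fp/\theta$ is not resonant. Let $\fw\se\theta$ be the leading monomial of $(\fp/\theta)^\dagger-a$, and put $\fn=\fp/\fw$. Since $(\theta/\fw)^\dagger\prec\fw$, we have $\fn^\dagger-a\asymp\fw$. So $\fn$ is not resonant and $\fn'-a\fn\asymp\fp$.

Suppose first that $b\in E$. We claim that there is a solution $y_0+y_1\lambda$ with
$$y_0,y_1\in E,\qquad y_0,y_1\pe b/\theta,\qquad y_1'=ay_1.$$
If no monomial is resonant, we remove the leading terms of the error one after another by transfinite induction, and get a solution with $y_1=0$. If $a=0$ we do the same, except that the monomial $\theta$ is removed by a constant multiple of $\lambda$. If $\fm$ is resonant, then by the case $a=0$ we have $a-\fm^\dagger=\eta'$ with $\eta\in E$ and $\eta\prec1$. The substitution $y=\fm e^\eta z$ reduces the equation to the case $a=0$. This proves the claim.

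Now the operator $y\mapsto y'-ay$ maps
$$y_0\lambda^j+y_1\frac{\lambda^{j+1}}{j+1}\qquad\text{to}\qquad b\lambda^j+j\theta y_0\lambda^{j-1},$$
and $\theta y_0\pe b$. By induction on $j$ the equation with right hand side $b\lambda^j$ has a solution in $E[\lambda]$ with all coefficients $\pe b/\theta$. Finally, if $\sum b_j\lambda^j\pe t^{-m}$, then all $b_j\pe t^{-m}$, and $\lambda^i/\theta\prec t^2$ for every $i$.
\end{proof}

In particular the derivation of $\LL$ is surjective. By Theorem \ref{adh} the field $\LL$ is $\omega$-free and newtonian.

\begin{lemma}\label{system}
Let $A\pe1$ be an $n\times n$ matrix over $\LL$. For every sufficiently large field $E=\LL_{r,N}$, with $\lambda=\ell_{r+1}$, the following holds. If $b\in E[\lambda]^n$ and $b\pe t^{-m}$, then there exists $y\in E[\lambda]^n$, such that $y'-Ay=b$ and $y\pe t^{2n-m}$.
\end{lemma}

\begin{proof}
By the cyclic vector theorem and Theorem \ref{adh}(6) the map $y\mapsto y'-Ay$ preserves a full flag in $\LL^n$. Let $\OO$ be the valuation ring. Every subspace meets $\OO^n$ in a direct summand, so the flag is spanned by the columns of a matrix $P\in GL_n(\OO)$. The substitution $y=Pz$ replaces $A$ by the matrix $P^{-1}AP-P^{-1}P'$, which is triangular and $\pe1$. Let $E$ contain the entries of $A$ and $P$. It remains to apply Lemma \ref{first} $n$ times.
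\end{proof}

\section{An embedding criterion}

\begin{definition}
Let $F$ be a l'H\^opital field with an element $t\succ1$, such that $t'=1$. A \textup{tower} in $F$ is a sequence $h_0=t,h_1,\dots,h_r$ of elements $\succ1$ with $h_{j+1}'\sim h_j^\dagger$ for $j<r$.
\end{definition}

For a tower we have $h_j^\dagger\sim1/(h_0\cdots h_j)$.

\begin{proposition}\label{embed}
Let $k\subset\C$ be a countable field. Let $F=k(t,x_1,\dots,x_n)$ be a l'H\^opital field in which $k$ consists of constants, $t\succ1$ and $t'=1$. If the values of the elements of some tower span $\Q\otimes\Gamma_F$, then the valued differential field $F$ embeds into $\LL$ over $k(t)$.
\end{proposition}

\begin{proof}
Let $h_0,\dots,h_r$ be this tower. A power of any $g\not\asymp1$ is a unit times a nontrivial monomial in the $h_j$, so $g^\dagger\se h_r^\dagger$. Hence $F$ is grounded. Using Theorem \ref{adh}(1) and (2) we make $F$ d-valued, adjoin $h_{r+1},h_{r+2},\dots$ with $h_{j+1}'=h_j^\dagger$, and take the algebraic closure. The result is $\omega$-free by (3). Let $F_1$ be its immediate newtonian extension given by (4). The field $F_1$ is algebraically closed, its field of constants $k_1$ is countable, and its value group is $\bigoplus_{j\geq0}\Q v(h_j)$.

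The derivation of $F_1$ is surjective, so we can choose $\lambda_0=t$ and $\lambda_{j+1}$ with $\lambda_{j+1}'=\lambda_j^\dagger$. By l'H\^opital's rule and induction $\lambda_j\sim h_j$. By (H2) we have $\lambda_{j+1}^m\prec\lambda_j$ for all $m$. Choose compatible roots of the $\lambda_j$, and let $K$ be the field they generate over $k_1$. An embedding $k_1\to\C$ over $k$ together with $\lambda_j^{1/N}\mapsto\ell_j^{1/N}$ embeds the valued differential field $K$ into $\LL$.

The field $K$ is d-valued and $\omega$-free, its value group is divisible, and $F_1$ is an immediate extension of $K$. So $K(x_1,\dots,x_n)$ is an immediate differentially algebraic extension of $K$. By Theorem \ref{adh}(4) it embeds into $\LL$ over $K$.
\end{proof}

\chapter{A polynomial case}

The aim of this Chapter is the following:

\begin{theorem}\label{poly}
Let $V$ be a polynomial vector field on $\C^n$ with an isolated zero of multiplicity $\mu>1$ at the origin. Then there exists a nonzero $\gamma\in\LL^n$, such that $\gamma\prec1$ and $\gamma'=V(\gamma)$.
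\end{theorem}

We look for points at which the logarithmic derivative along $V$ of a rational function $g$ is roughly proportional to $\log|g|$. For finitely many $g$ such points exist by a degree argument, and in the limit they give a l'H\^opital field. By following the index we arrange that this field satisfies the assumption of Proposition \ref{embed}.

Throughout the Chapter $V$ is as in Theorem \ref{poly}, and $k\subset\C$ is a countable algebraically closed field containing its coefficients. The variable $u$ stands for $1/t$. We put
$$\A=k[x_1,\dots,x_n,u],\qquad W=\sum_iV_i\frac{\partial}{\partial x_i}-u^2\frac{\partial}{\partial u}.$$

\section{Introduction}

We recall the degree of convex-valued maps \cite{cl}. Let $\Phi$ be an upper semicontinuous map on an open subset of $\C^n$, whose values are non-empty compact convex subsets of $\C^n$. Put $Z(\Phi)=\{x:0\in\Phi(x)\}$, and let $K$ be compact and relatively open in $Z(\Phi)$. Take a relatively compact open set $\Omega\supset K$ with $\overline\Omega\cap Z(\Phi)=K$. By separation and a partition of unity there is a continuous $w$ on $\partial\Omega$ with $\re\langle w(x),y\rangle>0$ for all $y\in\Phi(x)$. Its Brouwer degree depends only on $\Phi$ and $K$, and we denote it by $\ind(\Phi,K)$. We use two properties:
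\begin{enumerate}
\item[(I1)] the index is additive in $K$, and it is zero for $K=\emptyset$,
\item[(I2)] if $\Psi$ is another such map on a neighborhood of $K$, and $\Psi(x)\subset\Phi(x)$, then $\ind(\Psi,K\cap Z(\Psi))=\ind(\Phi,K)$.
\end{enumerate}

To avoid repeated passages to subsequences we work in a nonprincipal ultrapower $\sR$ of $\R$, and in $\sC=\sR[i]$ (see \cite{go}). Here $a\pe b$, or $a=O(b)$, means that $|a|\leq M|b|$ for some real $M$, and $a\prec b$ means that $b\neq0$ and $a/b$ is infinitesimal. Openness, compactness and the index are applied to internal sets and maps by transfer. We use \textit{overspill} in the following form. An internal set of finite numbers has a finite bound, and an internal set of infinitesimals has an infinitesimal bound.

Fix an infinite $\tau>0$ and put
$$\kappa=\frac1{\tau\log\tau},\qquad\eps_0=(\log\tau)^{-1/2}.$$
For $x\in\sC^n$ all functions and tangent vectors are taken at the point $(x,1/\tau)$.

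A \textit{fraction} is a pair $g=(p,q)$ of elements of $\A$, written $p/q$. It is \textit{regular} at $x$ if $p(x)q(x)\neq0$. We add, multiply and divide fractions by the usual formulas without cancelling, and we put $g^\dagger=(qWp-pWq)/(pq)$.

Nonzero numbers $a_1,\dots,a_m\in\sR$ are called \textit{independent} if $\sum\rho_ja_j\asymp\max|\rho_ja_j|$ for all rational $\rho_j$.

\begin{lemma}\label{vectors}
Let $P\subset\A$ be finite, and let $G$ be the set of fractions $p/q$ with $p,q\in P$. There exist a real number $C_P$ and a finite set $B\subset k$, such that at every $x\in\sC^n$ with $|x|\leq1$ the following holds.
\begin{enumerate}
\item There is a tangent vector $\xi$ with $\bigl|\xi p-p\log|p|\bigr|\leq C_P|p|$ for all $p\in P$ (where $0\log0=0$).
\item If $g\in G$ is regular, $g\pe1$ and $g-b\asymp1$ for all $b\in B$, then there is a tangent vector $\zeta$ with $\zeta g=1$ and $\zeta p\pe p$ for all $p\in P$.
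\item Let $g_1,\dots,g_m\in G$ be regular, and let the numbers $\log|g_j|$ be infinite and independent. Then there is a tangent vector $\zeta$, which kills all $p\in P$ vanishing at $x$, such that $\zeta g/g\pe1+\bigl|\log|g|\bigr|$ for all regular $g\in G$, and
$$\zeta g_j/g_j=O(1)\text{ for }j<m,\qquad\zeta g_m/g_m=\log|g_m|+O(1).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $0\notin P$. By \cite{hi} there is a projective birational morphism $\pi:M\to\C^{n+1}$ defined over $k$, with $M$ smooth, such that the zero set of $\prod_{p\in P}p\circ\pi$ is a simple normal crossing divisor, and every $g\in G$ is a morphism $M\to\mathbb P^1$. Let $B$ be the set of finite critical values of these morphisms restricted to the strata of the divisor, including the open stratum.

Cover the preimage of the closed unit polydisc by finitely many relatively compact charts with coordinates $|z_i|<1$, in which
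$$p\circ\pi=e_p\prod_iz_i^{\alpha_{p,i}}$$
and $e_p$ is a unit on the closure. Choose a point over $(x,1/\tau)$ and a chart containing it. Let $a_i$ be numbers such that all $a_iz_i$ are finite, with $a_i=0$ when $z_i=0$. The vector $\zeta_a=\pi_*\sum a_iz_i\,\partial/\partial z_i$ satisfies
$$\zeta_ap=p\cdot\Bigl(\sum_i\alpha_{p,i}a_i+O(1)\Bigr).$$

For (1) take $a_i=\log|z_i|$ when $z_i\neq0$. The bound is uniform, because $z\log|z|$ is bounded on the unit disc.

In (2) our point is infinitely close to a standard point of $M$, at which $g$ is finite and is a submersion on the stratum. Near this point there is a holomorphic vector field tangent to the divisor, along which $g$ has derivative $1$. We take its image.

For (3) let $H\subset\sR$ be the $\Q$-span of all $\log|e_p|$ and all $\log|z_i|$ with $z_i\neq0$. It is a finite-dimensional space filtered by orders of magnitude. Choosing bases of the graded pieces we extend $\log|g_1|,\dots,\log|g_m|$ to an independent basis of $H$. Let $\varphi:H\to\Q\log|g_m|$ be the coordinate projection. Then $\varphi(a)\pe a$ for all $a\in H$, so $\varphi$ kills finite numbers. Take $a_i=\varphi(\log|z_i|)$. For regular $g\in G$ we get $\zeta_ag/g=\varphi(\log|g|)+O(1)$, as required.
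\end{proof}

\section{The index of a condition}

By $S$ we always denote a finite set of fractions containing $x_1/1,\dots,x_n/1$ and $1/u$. By $P(S)$ we denote the set of their numerators and denominators. For $y\in\sC^n$ put $\partial_y=\sum y_i\,\partial/\partial x_i-u^2\,\partial/\partial u$. Thus $\partial_{V(x)}=W$ at $x$.

\begin{definition}
Let $C>0$ be real and let $\eps_0\leq\eps\leq\frac12$. We denote by $\Y^\eps_{S,C}(x)$ the set of all $y\in\sC^n$, such that for every $g=p/q\in S$
\begin{equation}\label{ineq}
\bigl|\,q\,\partial_yp-p\,\partial_yq-\kappa pq\log|g|\,\bigr|\leq\kappa|pq|\bigl(C+\eps\bigl|\log|g|\bigr|\bigr),
\end{equation}
where $pq\log|g|=0$ if $pq=0$. For $\eps=\frac12$ we omit the superscript.
\end{definition}

For regular $g$ this says that $\partial_yg/(\kappa g)$ differs from $\log|g|$ by at most $C+\eps\bigl|\log|g|\bigr|$. The sets $\Y^\eps_{S,C}(x)$ are convex. Their graph is closed, and they are locally bounded because of the fractions $x_i/1$. Hence they form an upper semicontinuous map.

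We produce their elements by \textit{normalization}. Let $\xi$ be a tangent vector which kills all $p\in P(S)$ vanishing at $x$. Assume that $\xi u/u=-\log\tau+O(1)$, and that for all regular $g\in S$
\begin{equation}\label{norm}
\bigl|\xi g/g-\log|g|\bigr|\leq C-1+\tfrac\eps2\bigl|\log|g|\bigr|.
\end{equation}
Comparing the $u$-components we see that $\kappa\nu\xi=\partial_y$ for some $y$ and some $\nu=1+O(1/\log\tau)$. Since $\eps\succ1/\log\tau$, we have $y\in\Y^\eps_{S,C}(x)$. In particular, by Lemma \ref{vectors}(1), these sets are non-empty for $|x|\leq1$ and $C\geq2C_{P(S)}+1$. We call such $C$ \textit{large}.

Fix a real $R<1$, such that $V$ has no zeros in $0<|x|\leq R$. On the set $0<|x|<R$ define
$$\Phi^\eps_{S,C}(x)=V(x)-\Y^\eps_{S,C}(x),\qquad Z^\eps_{S,C}=Z(\Phi^\eps_{S,C}).$$
At a point of $Z_{S,C}$ every regular $g\in S$ satisfies
\begin{equation}\label{size}
g^\dagger\pe\kappa\ \text{ if }g\asymp1,\qquad g^\dagger\asymp\kappa\log|g|\ \text{ if }g\not\asymp1.
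\end{equation}
On $Z^\eps_{S,C}$ with $\eps$ infinitesimal the second relation improves to $g^\dagger\sim\kappa\log|g|$.

\begin{proposition}\label{total}
The set $Z_{S,C}$ is compact and consists of infinitesimal points. For large $C$ its index is $\mu-1$.
\end{proposition}

\begin{proof}
Let $y\in\Y_{S,C}(x)$. The inequalities for $x_i/1$ give $y\pe\kappa$ and
$$\re\langle y,x\rangle\leq\kappa|x|^2\bigl(C-\tfrac12\bigl|\log|x|\bigr|\bigr).$$
If $x\in Z_{S,C}$, then $V(x)$ is infinitesimal, and hence so is $x$. Since $|V(x)|\leq M|x|$ with $M$ real, there is an infinitesimal $r_0>0$, such that $\re\langle x,V(x)-y\rangle>0$ whenever $0<|x|\leq r_0$. So $Z_{S,C}$ is a compact subset of the shell $r_0<|x|<R/2$. To compute the index we can take $w=V$ on the outer sphere and $w=x$ on the inner one. Their degrees are $\mu$ and $1$.
\end{proof}

The next lemma shows that $Z_{S,C}$ splits according to the asymptotic behavior of functions.

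\begin{lemma}\label{gap}
Let $p\in\A$ and let $g$ be a fraction. There exists $S$, such that for every $C$ and at every point of $Z_{S,C}$:
\begin{enumerate}
\item $p=0$ or $|p|\geq e^{-\tau^2}$,
\item if $g$ is regular and $g\asymp1$, then $g^\dagger\prec\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p_j=W^jp$. The ring $\A$ is noetherian, so $p_m\in(p_0,\dots,p_{m-1})$ for some $m\geq1$. Include in $S$ all $p_j/1$ with $j<m$. By \eqref{ineq} we have $|p_{j+1}|\leq|p_j|^{1/2}$ on $Z_{S,C}$. Suppose that $0<|p|<e^{-\tau^2}$, and choose $j<m$ with the largest $|p_j|$. Then $p_{j+1}\pe p_j$, so $p_j^\dagger\pe1$. But $|p_j|\leq\exp(-\tau^2/2^j)$, and \eqref{size} gives $p_j^\dagger\se\kappa\tau^2\succ1$. This contradiction proves (1).

Define fractions $e_0=1/u$ and $e_{j+1}=e_j^\dagger/g^\dagger$, and include in $S$ the fractions $g,e_0,\dots,e_n$. Suppose that (2) fails at $x$. Then $g^\dagger\asymp\kappa$. By \eqref{size} and induction every $e_j$ is regular and infinite, with $e_{j+1}\asymp\log|e_j|$. Thus $e_0,\dots,e_{n+1}$ have the magnitudes of $\tau,\log\tau,\log\log\tau,\dots$, so they are algebraically independent over $k$. This is impossible, since they lie in the field $k(x_1,\dots,x_n,\tau)$.
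\end{proof}

\begin{definition}
A \textup{test} is a subset of $\sC^n$ of the form $\{p=0\}$ or $\{p\prec q\}$, where $p,q\in\A$. A \textup{condition} is a finite Boolean combination of tests. We say that $S$ \textup{isolates} a condition $D$, if for every $C$ the set $D\cap Z_{S,C}$ is internal, open and closed in $Z_{S,C}$.
\end{definition}

\begin{proposition}\label{index}
Every condition $D$ is isolated by some $S$. For such $S$ and large $C$ the number
$$\ind D=\ind(\Phi_{S,C},D\cap Z_{S,C})$$
does not depend on $S$ and $C$. It is additive in $D$, and $\ind\sC^n=\mu-1$.
\end{proposition}

\begin{proof}
If $S$ isolates $D$, then so does every larger set. So for the first assertion it is enough to consider tests. For $\{p=0\}$ use Lemma \ref{gap}(1). For $\{p\prec q\}$ we may then restrict to the part where $g=p/q$ is regular. Let $S$ contain $g$ and satisfy Lemma \ref{gap}(2). If $g\asymp1$, then $g^\dagger/\kappa$ is infinitesimal, and \eqref{ineq} gives $\bigl|\log|g|\bigr|\leq2C+1$. So the test is cut out by $\log|g|<-2C-2$, and equally by $\log|g|\leq-2C-2$.

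If $S\subset S'$ and $C\leq C'$, then $\Phi_{S,C}$ and $\Phi_{S',C'}$ are both contained in $\Phi_{S,C'}$. Hence the independence follows from (I2). The rest follows from (I1) and Proposition \ref{total}.
\end{proof}

\section{Exponentials and irrational exponents}

Take fractions $h_0=1/u,h_1,\dots,h_r$ and $f$, an integer $d\geq1$, and a Laurent monomial $\fm$ in $h_0,\dots,h_r$. Put $c=(f^\dagger)^d/\fm$. With these data we associate the condition $T$, which says that all $h_j,h_j^\dagger,f,f^\dagger$ are regular and
\begin{equation}\label{T}
h_j\succ1,\qquad h_{j+1}h_{j+1}^\dagger\sim h_j^\dagger,\qquad f\not\asymp1,\qquad c\asymp1.
\end{equation}
On $T$ we have $h_j^\dagger\sim1/(h_0\cdots h_j)$. The functions $t^{-\alpha}$ and $e^{-\sqrt{\log t}}$ from Example \ref{bad} behave like $f$.

\begin{proposition}\label{key}
Let $D\subset T$ be a condition with $\ind D\neq0$. Then there exist $j$ and a nonzero rational number $\rho$, such that
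$$\ind\bigl(D\cap\{f^\dagger\sim\rho h_j^\dagger\}\bigr)\neq0.$$
\end{proposition}

We divide the proof into two lemmas. In the first one we let $c$ drift, and in the second one we let $f$ rotate.

\begin{lemma}\label{drift}
For every condition $D\subset T$ there is a finite set $B\subset k$, such that the condition $D'=D\cap\{c-b\asymp1\text{ for all }b\in B\}$ has index zero.
\end{lemma}

\begin{proof}
Let $S$ isolate $D$, contain $h_0,\dots,h_r,f,c$, and satisfy Lemma \ref{gap}(2) for $c$. Take $B$ from Lemma \ref{vectors} for $P(S)$, and add $0$ to it. Write $c=p/q$, and let $S_1$ consist of $S$ and of the fractions $c-b=(p-bq)/q$ for $b\in B$. On $D\cap Z_{S_1,C}$ we have $Wc\prec\kappa$. As in the proof of Proposition \ref{index}, there $|c-b|$ is either infinitesimal or at least $e^{-2C-1}$. So $S_1$ isolates $D'$.

Choose a real $\delta>0$ with $\log\delta<-2C_{P(S_1)}-2$, so small that the discs $|w-b|\leq\delta$ for $b\in B$ and the set $|w|\geq1/\delta$ are disjoint. There is a continuous function $Y:\C\to\C$ without zeros on $\R\setminus B$, such that
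$$Y(w)=b-w\ \text{ for }|w-b|\leq\delta,\qquad Y(w)=w\ \text{ for }|w|\geq1/\delta.$$
Indeed, on each of the remaining real intervals we join the given boundary values by a path in $\C\setminus\{0\}$, and then we extend arbitrarily. Where $c$ is regular, let $\Y'(x)$ be the set of those $y\in\Y^{\eps_0}_{S_1,C}(x)$ for which
\begin{equation}\label{dr}
\re\bigl(\partial_yc\cdot\overline{Y(c)}\bigr)\geq\kappa|Y(c)|^2.
\end{equation}
This is a closed convex constraint.

We claim that for a suitable $C$ all $\Y'(x)$ are non-empty. Take $\xi$ from Lemma \ref{vectors}(1) for $P(S_1)$. If $|c-b|\leq\delta$ for some $b\in B$, or $|c|\geq1/\delta$, then by the choice of $\delta$ the normalization of $\xi$ satisfies \eqref{dr}. Otherwise take $\zeta$ with $\zeta c=1$ from Lemma \ref{vectors}(2) for $P(S)$. It satisfies also $\zeta(p-bq)\pe q\asymp p-bq$. The number $a=2Y(c)-\xi c$ is finite. So $\xi+a\zeta$ satisfies \eqref{norm} with some finite $C$, and its normalization satisfies \eqref{dr}. Thus for each $x$ the least integer $C$ with $\Y'(x)\neq\emptyset$ is finite. By overspill one $C$ works for all $x$.

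By (I2) it is now enough to show that no $x\in D'$ has $V(x)\in\Y'(x)$. At such a point $h_j^\dagger\sim\kappa\log|h_j|$ and $f^\dagger\sim\kappa\log|f|$. Since $h_0=\tau$ and $h_{j+1}\sim h_j^\dagger/h_{j+1}^\dagger$, all $h_j$ have infinitesimal arguments. Hence the standard part of $c$ is real. It is not in $B$, so $Y(c)\asymp1$. Now \eqref{dr} gives $Wc\se\kappa$, which is a contradiction.
\end{proof}

\begin{lemma}\label{rotate}
Let $b\in k\setminus\{0\}$ and let $D\subset T\cap\{c\sim b\}$ be a condition. Assume that $D$ is disjoint from $\{f^\dagger\sim\rho h_j^\dagger\}$ for all $j$ and all rational $\rho$ with $\rho^d=b$. Then $\ind D=0$.
\end{lemma}

\begin{proof}
Let $S$ isolate $D$ and contain $h_0,\dots,h_r,f$. Put $C=2C_{P(S)}+2$. On the internal set $D\cap Z_{S,C}$ the numbers
$$c-b,\qquad\frac{h_{j+1}h_{j+1}^\dagger}{h_j^\dagger}-1,\qquad\frac1{\log|h_j|},\qquad\frac1{\log|f|}$$
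are infinitesimal. By overspill their absolute values are bounded by one infinitesimal $\delta\geq1/\log\tau$. Put
$$\eps=\delta^{1/4},\qquad\sigma=\delta^{1/2},\qquad\eta=\delta^{3/4},\qquad K=D\cap Z^\eps_{S,C}.$$
By (I2) we have $\ind D=\ind(\Phi^\eps_{S,C},K)$.

We claim that on $K$ the numbers $\log|h_0|,\dots,\log|h_r|,\log|f|$ are independent. The numbers $\log|h_j|\sim h_j^\dagger/\kappa$ have strictly decreasing magnitudes. So if the claim fails, then $\log|f|\sim\rho\log|h_j|$ for some $j$ and some nonzero rational $\rho$. Then $f^\dagger\sim\rho h_j^\dagger$, and
$$b\,\fm\sim\rho^d(h_0\cdots h_j)^{-d}.$$
Distinct monomials in the $h_i$ have distinct magnitudes, so $\rho^d=b$. This is excluded by the assumption.

Let $O$ be the set of points at which $h_0,\dots,h_r,f$ are regular, and the logarithms of their absolute values differ by less than $1$ from those at some point of $K$. It is an internal open neighborhood of $K$. On $O$ these logarithms are still independent, and their inverses are $O(\delta)$. For $x\in O$ let $\Y'(x)$ be the set of those $y\in\Y^\eps_{S,C}(x)$ for which
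\begin{equation}\label{rot}
\Bigl|\frac{\partial_yh_j}{\kappa h_j\log|h_j|}-1\Bigr|\leq\eta\ \text{ for all }j,\qquad\Bigl|\frac{\partial_yf}{\kappa f\log|f|}-(1+i\sigma)\Bigr|\leq\eta.
\end{equation}
These constraints are again closed and convex. Take $\xi$ from Lemma \ref{vectors}(1), and $\zeta$ from Lemma \ref{vectors}(3) applied to $h_0,\dots,h_r,f$. Since $\sigma\prec\eps$, the vector $\xi+i\sigma\zeta$ satisfies \eqref{norm}. For its normalization the left hand sides of \eqref{rot} are $O(\delta)$. So $\Y'(x)\neq\emptyset$.

By (I2) it is enough to show that no $x\in K$ has $V(x)\in\Y'(x)$. At such a point $\arg h_j^\dagger=O(\eta)$. Hence $\arg h_j=O(\eta)$ for all $j$, and modulo $\pi$ we get
$$\arg b=\arg c+O(\delta)=d\arctan\sigma+O(\eta).$$
The right hand side is a nonzero infinitesimal, because $\eta\prec\sigma\prec1$. This is impossible, as $b$ is a standard complex number.
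\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{drift} and additivity there is $b\in k$, such that $D_b=D\cap\{c-b\prec1\}$ has nonzero index. We have $b\neq0$, since $c\asymp1$ on $D$. The conditions $D_b\cap\{f^\dagger\sim\rho h_j^\dagger\}$ with $\rho$ rational and $\rho^d=b$ are finitely many and pairwise disjoint. By Lemma \ref{rotate} the rest of $D_b$ has index zero. So one of them has nonzero index.

We may replace $D_b$ by $D$ in this condition. Indeed, let $S$ contain all $h_i$. On $Z_{S,C}$ distinct monomials in the $h_i$ have distinct magnitudes, by \eqref{size}. Our condition meets $Z_{S,C}$ for large $C$, so $\fm=(h_0\cdots h_j)^{-d}$. Therefore on $T$ the relation $f^\dagger\sim\rho h_j^\dagger$ implies $c\sim b$.
\end{proof}

\section{Construction of a solution}

\begin{proof}[Proof of Theorem \ref{poly}]
There are countably many tests, and countably many data $(h_0,\dots,h_r,f,d,\fm)$. We go through all of them and construct conditions
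$$\sC^n=D_0\supset D_1\supset D_2\supset\cdots$$
of nonzero index. We can start, because $\ind D_0=\mu-1\neq0$. Given a test, we intersect the current condition with it or with its complement, so that the index stays nonzero. Given data, we do the same with the associated condition $T$. If we have chosen $T$, then we shrink the condition once more by Proposition \ref{key}.

Let $S_m$ be increasing sets which exhaust all fractions, such that $S_m$ isolates $D_m$. For a large $C_m$ choose a point $x^{(m)}\in D_m\cap Z_{S_m,C_m}$. Every test either contains almost all of these points or misses almost all of them.

The polynomials vanishing at almost all $x^{(m)}$ form a prime ideal $I\subset\A$. By \eqref{ineq} for the fractions $p/1$ it is stable under $W$. So the fraction field $F$ of $\A/I$ is a differential field. The tests $\{p\prec q\}$ containing almost all $x^{(m)}$ define a valuation on $F$. Put $t=1/u$, and let $\gamma\in F^n$ be the class of $(x_1,\dots,x_n)$. Then
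$$t\succ1,\qquad t'=1,\qquad0\neq\gamma\prec1,\qquad\gamma'=V(\gamma).$$

The field $F$ is a l'H\^opital field. Indeed, let $0\neq a\pe1$ and $g\not\asymp1$. By \eqref{size}, at almost all $x^{(m)}$ we have
$$a'\pe\kappa|a|\bigl(1+\bigl|\log|a|\bigr|\bigr)\pe\kappa\prec g^\dagger.$$
This is (H1), and (H2) follows from \eqref{size} as well. By (H1), elements $g\not\asymp1$ whose logarithmic derivatives have distinct values have $\Q$-independent values. Since $F$ has finite transcendence degree over $k$, it is grounded. Let $\theta$ be a smallest element of the form $g^\dagger$ with $g\not\asymp1$.

Now we build a tower, starting from $h_0=t$. Suppose that $h_j$ is defined and $h_j^\dagger\succ\theta$. Put
$$g=h_j^\dagger/\theta\succ1,\qquad e=\theta/g^\dagger\pe1,\qquad h_{j+1}=ge=h_j^\dagger/g^\dagger.$$
By \eqref{dagger} we have $e^\dagger\prec g^\dagger$. Hence $h_{j+1}\succ1$ by (H2), and $h_{j+1}^\dagger\sim g^\dagger$. So $h_{j+1}'\sim h_j^\dagger$ and $h_{j+1}^\dagger\prec h_j^\dagger$. After finitely many steps we get a tower $h_0,\dots,h_r$ with $h_r^\dagger\asymp\theta$. Let $\Delta$ be the $\Q$-span of the values $v(h_j)$. Note that $v(\theta)\in\Delta$.

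Suppose that $v(f)\notin\Delta$ for some $f\in F^\times$, and choose such $f$ with the smallest $f^\dagger$. By \eqref{dagger} we have $(\theta/f^\dagger)^\dagger\prec f^\dagger$, so $v(\theta/f^\dagger)\in\Delta$. Hence $(f^\dagger)^d\asymp\fm$ for some $d\geq1$ and some Laurent monomial $\fm$ in the $h_j$. Represent the $h_j$ and $f$ by fractions. Then \eqref{T} holds at almost all $x^{(m)}$, so for these data we have chosen $T$. Consequently $f^\dagger\sim\rho h_j^\dagger$ in $F$, where $\rho=a/b$ with $a,b\in\Z$. The element $f_1=f^b/h_j^a$ satisfies $v(f_1)\notin\Delta$ and $f_1^\dagger\prec f^\dagger$. This contradicts the choice of $f$.

So the tower spans $\Q\otimes\Gamma_F$. By Proposition \ref{embed} the field $F$ embeds into $\LL$, and the image of $\gamma$ is the required solution.
\end{proof}

\chapter{A formal case}

In this Chapter $V$ is a formal vector field. We apply Theorem \ref{poly} to a jet of $V$ and correct the resulting solution. This works because all estimates depend only on $n$ and $\mu$. By $V^{(m)}$ we denote the $m$-jet of $V$.

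\section{Approximate solutions}

\begin{proposition}\label{hensel}
Let $\gamma_0\in\LL^n$ have positive order, and assume that
$$V(\gamma_0)-\gamma_0'\pe t^{-4n-1}.$$
Then there exists $\gamma\in\LL^n$, such that $\gamma'=V(\gamma)$ and $\gamma-\gamma_0\pe t^{-2n-1}$.
\end{proposition}

\begin{proof}
Let $A$ be the Jacobian matrix of $V$ at $\gamma_0$. Take $E=\LL_{r,N}$ and $\lambda$ from Lemma \ref{system}, with $\gamma_0\in E^n$. Write $e(\gamma)=V(\gamma)-\gamma'$. We construct $\gamma_j\in E[\lambda]^n$, such that
$$\gamma_j-\gamma_0\pe t^{-2n-1},\qquad e(\gamma_j)\pe t^{-4n-1-j}.$$
Suppose that $\gamma_j$ is given. For large $m$ the vector $b=V^{(m)}(\gamma_j)-\gamma_j'\in E[\lambda]^n$ satisfies $e(\gamma_j)-b\pe t^{-4n-2-j}$. By Lemma \ref{system} there is $y\in E[\lambda]^n$ with $y'-Ay=b$ and $y\pe t^{-2n-1-j}$. Put $\gamma_{j+1}=\gamma_j+y$. Then
$$e(\gamma_{j+1})=\bigl(e(\gamma_j)-b\bigr)+\bigl(V(\gamma_j+y)-V(\gamma_j)-Ay\bigr).$$
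The second summand is $\pe t^{-2n-1}y\pe t^{-4n-2-j}$, which completes the step.

All $\gamma_j$ have entries in $\LL_{r+1,N}$, which is a field of Laurent series in $t^{-1/N}$. They converge there, and the limit is the required solution.
\end{proof}

To see that the correction does not produce the zero solution we need a lower bound.

\begin{lemma}\label{bounds}
Let $V$ be polynomial, with an isolated zero of multiplicity $\mu$. If $\gamma\in\LL^n$ satisfies $0\neq\gamma\prec1$ and $\gamma'=V(\gamma)$, then
$$t^{-2n}\prec\gamma\prec t^{-1/\mu}.$$
\end{lemma}

\begin{proof}
In the local ring of the origin $x_i^\mu\in(V_1,\dots,V_n)$. So $\gamma_i^\mu\pe V(\gamma)=\gamma'\prec1/t$, which is the upper bound.

Let $s$ be a largest component of $\gamma$. Split the linear part of $V$ into a nilpotent block $J$ and an invertible block, and write $\gamma=(\alpha,\beta)$ accordingly. Since $\beta'\pe\beta/t$, the equation for $\beta$ gives $\beta\pe s^2$. Hence $\alpha\asymp s$ and $\alpha'-J\alpha\pe s^2$. Put $\eta=e^{-tJ}\alpha$, so that $t^{1-n}s\pe\eta\pe t^{n-1}s$.

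Suppose that $s\pe t^{-2n}$. Then $0\neq\eta\prec1$ and
$$\eta'\pe t^{n-1}s^2\pe t^{2n-2}s\,\eta\pe t^{-2}\eta.$$
So a largest component $\eta_i$ satisfies $\eta_i^\dagger\pe(1/t)'$, contrary to (H1).
\end{proof}

\section{The separatrix theorem}

\begin{proof}[Proof of Theorem \ref{main}]
If $\mu=1$, then the linear part of $V$ is invertible. A solution of positive order satisfies $\gamma\asymp V(\gamma)=\gamma'\pe\gamma/t$, so it is zero. This proves $(2)\Rightarrow(1)$.

For $(1)\Rightarrow(2)$ put $m=\mu(4n+1)$. The ideal $(V_1,\dots,V_n)$ contains all monomials of degree $\mu$. By Nakayama's lemma the components of $V^{(m)}$ generate the same ideal, so $V^{(m)}$ has an isolated zero of multiplicity $\mu$. Let $\gamma_0$ be the solution for $V^{(m)}$ given by Theorem \ref{poly}. By Lemma \ref{bounds} it has positive order, and
$$V(\gamma_0)-\gamma_0'=(V-V^{(m)})(\gamma_0)\pe t^{-m/\mu}=t^{-4n-1}.$$
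Proposition \ref{hensel} gives an exact solution $\gamma$ with $\gamma-\gamma_0\pe t^{-2n-1}$. It has positive order, and it is nonzero because $\gamma_0\succ t^{-2n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sep}]
If $1<\mu<\infty$, we use Theorem \ref{main}. If $\mu=\infty$, then $V$ vanishes on a formal curve $\varphi(s)$, and we take $\gamma=\varphi(1/t)$.

The case $\mu=1$ is classical. Let $a\neq0$ be an eigenvalue of the linear part with the largest absolute value, and let $\varphi_1$ be its eigenvector. For $j\geq2$ the number $ja$ is not an eigenvalue. So the equation $V(\varphi(s))=as\,d\varphi/ds$ can be solved recursively for $\varphi=\varphi_1s+\varphi_2s^2+\cdots$. Again we take $\gamma=\varphi(1/t)$.
\end{proof}

\section{Remarks}

By \cite{gl,lo} logarithms cannot be omitted from Theorem \ref{sep} for $n\geq3$. Our proof does not bound their number.

\begin{question}
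What is the least $r=r(n)$, such that every vector field on $(\C^n,0)$ vanishing at the origin has a logarithmic separatrix with entries in some $\LL_{r,N}$? Is $r=1$ always enough?
\end{question}

Our results are formal. In particular they do not contain the convergence statement of the Camacho--Sad theorem.

\begin{question}
Does every holomorphic vector field on $(\C^n,0)$ vanishing at the origin have a logarithmic separatrix which converges for large $t$?
\end{question}

\end{document}
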